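\documentclass[a4paper, reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{lmodern}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\numberwithin{equation}{section}

\newcommand\SL{\operatorname{SL}}
\newcommand\GL{\operatorname{GL}}
\newcommand\diag{\operatorname{diag}}
\newcommand\hgt{\operatorname{ht}}
\newcommand\N{\mathrm{N}}
\newcommand\Sob{\mathcal{S}}
\newcommand\cN{\mathcal{N}}
\newcommand\cX{\mathcal{X}}
\newcommand\cO{\mathcal{O}}
\newcommand\bn{\mathbf{n}}
\newcommand\ba{\mathbf{a}}
\newcommand\bu{\mathbf{u}}
\newcommand\bw{\mathbf{w}}
\newcommand\bz{\mathbf{z}}
\newcommand\eps{\varepsilon}

\title[Shifted convolution sums over number fields]{The shifted convolution of $\GL(3)$ and $\GL(2)$ coefficients over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary 11N37; Secondary 11F30, 11F70}
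\keywords{divisor function, cusp forms, shifted convolution sum, number fields, noncongruence subgroups}

\begin{abstract}
We bound the smoothed shifted convolution of the coefficients of a $\GL(3)$ cusp form with the divisor function, or with the coefficients of a $\GL(2)$ cusp form, by $x^{5/6+\eps}$. The bound holds over every number field and for arbitrary ramification, and it comes from square-root cancellation in mean square over $x^{2/3}$ shifts. The argument also covers cusp forms for noncongruence subgroups, uniformly in the index.
\end{abstract}
\maketitle

\section{Introduction}

After the binary additive divisor problem, the first shifted convolution sums one meets are
\[ \sum_n w\Big(\frac nx\Big) d_3(n) d(n+h) \quad\text{and}\quad \sum_n w\Big(\frac nx\Big) d_3(n) a(n+h), \]
where $w$ is a smooth weight and $a(n)$ are the normalized coefficients of a holomorphic cusp form. For $h\ll x^{2/3}$, Topacogullari \cite{Top} evaluated them with an error $O(x^{5/6+\theta/3+\eps})$, where $\theta$ is the exponent towards Selberg's eigenvalue conjecture. His proof starts by splitting $d_3(n)$ into three variables.

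No such splitting exists when $d_3(n)$ is replaced by the coefficients of a cusp form on $\GL(3)$. For $\SL_3(\mathbb Z)$, Munshi \cite{Mun} obtained the first power saving in the second sum, and Xi \cite{Xi} improved the bound to $x^{21/22+\eps}$. For the first sum, Blomer and Li \cite{BL} obtained the exponent $\frac{41}{42}$, and Hu and L\"u \cite{HL} the exponent $\frac{21}{22}$. These works use the circle method and bounds for exponential sums over finite fields. Over number fields, convolutions of two $\GL(2)$ forms were treated by Blomer and Harcos \cite{BH} and Maga \cite{Mag}, but we know of no power saving for a $\GL(3)$ cusp form over any field other than $\mathbb Q$. We prove one for all number fields, with an exponent that depends neither on the field nor on $\theta$.

Let $F$ be a number field with ring of integers $\cO$. Let $F_\infty=\prod_v F_v$ be the product of its archimedean completions, and put $\N(y):=\prod_v|y_v|^{d_v}$ with $d_v=[F_v:\mathbb R]$. Fix a unitary cuspidal automorphic representation $\pi$ of $\GL_3(\mathbb A_F)$. For nonzero $n\in\cO$, let $\lambda(n)$ and $d(n)$ be the coefficients of $L(s,\pi)$ and $\zeta_F(s)^2$ at the ideal $(n)$. Given $w\in C_c^\infty(F_\infty^\times\times F_\infty^\times)$, a vector $X=(X_v)$ of positive reals with $x:=\N(X)\geq1$, and $h\in\cO$, set
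\[ D_w(X;h):=\sum_{n\in\cO} w\Big(\frac nX,\frac{n+h}X\Big)\lambda(n)\,d(n+h). \]
Define $A_w(X;h)$ in the same way, with $d$ replaced by the coefficients $a$ of $L(s,\sigma)$ for a unitary cuspidal automorphic representation $\sigma$ of $\GL_2(\mathbb A_F)$. Rankin--Selberg theory bounds both sums by $x^{1+\eps}$.

\begin{thm}\label{thm: main}
For $\N(h)\ll x^{2/3}$ we have
\[ D_w(X;h)\ll x^{\frac56+\eps}\quad\text{and}\quad A_w(X;h)\ll x^{\frac56+\eps}, \]
with implied constants depending only on $F$, $\pi$, $\sigma$, $w$ and $\eps$.
\end{thm}

This is a consequence of the following mean value estimate, which exhibits square-root cancellation as soon as there are $x^{2/3}$ shifts.

\begin{thm}\label{thm: mean square}
For every vector $H=(H_v)$ of positive reals,
\[ \sum_{\substack{h\in\cO\\ |h_v|\leq H_v}}\big(|D_w(X;h)|^2+|A_w(X;h)|^2\big)\ll x^{1+\eps}\big(\N(H)+x^{\frac23}\big), \]
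with an implied constant depending only on $F$, $\pi$, $\sigma$, $w$ and $\eps$.
\end{thm}

The $\GL(2)$ factor enters our proof only through $L^2$-norms, so it need not come from a congruence subgroup. Take $F=\mathbb Q$, let $\Gamma$ be any subgroup of finite index $q$ in $\SL_2(\mathbb Z)$, and let $r\geq1$ be minimal with $\left(\begin{smallmatrix}1&r\\0&1\end{smallmatrix}\right)\in\Gamma$. Let
\[ \varphi(z)=\sum_{n\geq1}a(n)\,n^{\frac{\kappa-1}2}e\Big(\frac{nz}r\Big) \]
be a holomorphic cusp form of integral weight $\kappa$ for $\Gamma$, and let $\|\varphi\|^2$ be the mean value of $|\varphi(z)|^2(\operatorname{Im}z/r)^\kappa$ on $\Gamma\backslash\mathbb H$.

\begin{thm}\label{thm: subgroups}
For $x\geq1$ and $|h|\leq rx^{2/3}$ we have
\[ \sum_n w\Big(\frac nx,\frac{rn+h}{rx}\Big)\lambda(n)\,a(rn+h)\ll q^{\frac12}x^{\frac56+\eps}\|\varphi\|, \]
with an implied constant depending only on $\pi$, $\kappa$, $w$ and $\eps$.
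\end{thm}

Taking $\varphi(z)=\varphi_0(z/r)$ with $\varphi_0$ of level one, we obtain a power saving for $r\leq x^{1/3-\eps}$ in the cuspidal analogue of the sums studied by Pitt \cite{Pitt}.

The method has its limits. It needs $\pi$ to be cuspidal, and it saves nothing when $\N(h)\asymp x$, a case which the circle method over $\mathbb Q$ does cover. Nor does it reach two factors of degree three: for $d_3(n)d_3(n+h)$ the leading term is now known by work of Walsh \cite{Wal}, but we do not obtain a power saving.

Kloosterman sums play no part in the proof. We restrict the product of the two automorphic forms to closed orbits of the affine group $\SL_2\ltimes\mathbb G_a^2$. The shift $h$ then labels the irreducible representations of this group, and the mean square in Theorem \ref{thm: mean square} turns into an average of matrix coefficients. Poisson summation over $3\times2$ matrices relates a matrix coefficient of size $t$ at length $x$ to one of the same kind at length $\N(t)^6/x$, and this relation can be iterated. Bounding periods through matrix coefficients along unipotent orbits is an idea of Venkatesh \cite{Ven}, and Fourier analysis on the affine group was used for equidistribution by Str\"ombergsson \cite{Str}. The Poisson summation is the classical one behind the functional equation of maximal parabolic Eisenstein series. The iteration is modelled on Heath-Brown's proof of the quadratic large sieve \cite{HB}.

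\section{Prerequisites}

Throughout, $\eps$ is a small and $B$ a large positive number. Both are at our disposal and may change between formulas. The letter $v$ denotes an archimedean place, $S$ a set of such places, and $F_S:=\prod_{v\in S}F_v$. Vectors in $F_S^\times$ and matrices in $\SL_i(F_S)$ are extended by $1$ outside $S$. We write $\psi(y):=e(\operatorname{Tr}y)$ and
\[ \bn(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad \bar\bn(s)=\begin{pmatrix}1&0\\s&1\end{pmatrix},\quad \ba(c)=\begin{pmatrix}c^{-1}&0\\0&c\end{pmatrix},\quad \bw=\begin{pmatrix}0&1\\-1&0\end{pmatrix}. \]
We embed $\SL_2$ in the upper left corner of $\SL_3$, and for a column $u=(u_1,u_2)^{\mathsf T}$ we put
\[ \bu(u)=\begin{pmatrix}1_2&u\\0&1\end{pmatrix},\qquad \bz(c)=\diag(c^{-1},c^{-1},c^2). \]
Groups and their Lie algebras act on functions by right translation.

\subsection{Sobolev norms}

Let $\Gamma_2$ be a subgroup of finite index in $\SL_2(\cO)$, and let $\Gamma_3$ be the principal congruence subgroup of some level $\mathfrak q$ in $\SL_3(\cO)$. We give $\cX_i:=\Gamma_i\backslash\SL_i(F_\infty)$ its invariant probability measure. Implied constants may depend on $F$ and $\mathfrak q$, but never on $\Gamma_2$. Let $\|g\|$ be the largest modulus of an entry of $g$ or $g^{-1}$, and let $\hgt(g)$ be the minimum of $\|\gamma g\|$ over $\gamma\in\SL_i(\cO)$.

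We write $\Sob(f):=\sum_D\|Df\|_2$, where $D$ runs over the monomials up to some fixed degree in a basis of the Lie algebra. As in \cite{MV}, this degree is not displayed. An inequality means that for every choice of degrees on the left there is a choice on the right, which may depend on $\eps$ and $B$.

The letter $\phi$ is reserved for smooth vectors in $L^2_{\mathrm{cusp}}(\cX_3)$. They satisfy
\begin{align}
\phi(g)&\ll\hgt(g)^{-B}\Sob(\phi),\label{eqn: rapid decay}\\
\langle\bu(u)\phi,\phi\rangle&\ll\prod_v(1+\|u_v\|)^{-d_v(1-\eps)}\,\Sob(\phi)^2.\label{eqn: mixing}
\end{align}
The first bound is the rapid decay of cuspidal functions (see \cite[\S2.4]{MV}). For the second, note that by the Howe--Moore theorem no nonzero cuspidal vector is fixed by $\bu(F_v^2)$. The restriction to $\SL_2(F_\infty)$ is therefore induced from $\bn(F_\infty)$ (see \S\ref{subsection: affine}) and hence tempered. Now apply \cite{CHH}, using that $\bu(u)$ is conjugate to $\bn((\|u_v\|)_v)$ under the maximal compact subgroup.

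Fix a product $\chi_0$ of Schwartz functions on the spaces $F_v^2$, $v\in S$, whose Fourier transforms vanish near the origin, such that $\int\chi_0(u)\psi(u_2)\,du=1$.

\begin{lemma}\label{lemma: rescaling}
For $\ell\in F_S^\times$ with positive entries, put
\[ \phi_\ell:=\int_{F_S^2}\chi_0(u)\,\bu(u)\bz(\ell^{-1/3})\phi\,du. \]
Then $\Sob(\phi_\ell)\ll\N(\ell)^{\frac12-\eps}(1+\|\ell\|)^{-B}\Sob(\phi)$.
\end{lemma}

\begin{proof}
Let $D$ be a monomial of degree $j$. We move it past $\bu(u)$ and order the result so that derivatives along $\bu$ come first and derivatives along the opposite parabolic subgroup come last. The former are transferred to the weight by partial integration. Moving one of the latter past $\bz(\ell^{-1/3})$ multiplies it by $1$ or by some $\ell_v$. Thus
\[ \|D\phi_\ell\|_2\ll(1+\|\ell\|)^j\sum_{\chi,D'}\Big\|\int\chi(u)\,\bu(u/\ell)D'\phi\,du\Big\|_2, \]
a finite sum over Schwartz functions $\chi$ and monomials $D'$. After squaring out, \eqref{eqn: mixing} bounds each norm by $\N(\ell)^{(1-\eps)/2}\Sob(\phi)$. At the places with $\ell_v>1$ we first write $\chi_0$ as a high power of the Laplacian applied to a Schwartz function, and move the derivatives onto $\phi$. Each of them gains a factor $\ell_v^{-1}$.
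\end{proof}

For $Z\geq2$, let $\mathcal F_Z$ be the space of smooth functions on $\cX_2$ supported in $\hgt\leq Z$. We need a norm that is small when a function has no low frequencies along $\bn$. Let $T=(T_v)$ be a vector of reals $T_v\geq1$. A \emph{$T$-monomial of order $j$} is a product which contains, for every $v$, exactly $j$ factors, each of them either the scalar $1/T_v$ or an element of a fixed real basis of $\mathfrak n_v:=F_ve_{12}$. We put
\[ \Sob_T(f):=\inf\Big\{\sum_D\Sob(f_D)\;:\;f=\sum_DDf_D,\ f_D\in\mathcal F_Z\Big\}, \]
where $D$ runs over the $T$-monomials of some order, to which our convention on degrees also applies. Call $b\in\SL_2(F_\infty)$ \emph{$T$-bounded} if $\|b\|\ll1$ and its lower left entry is $\ll1/T_v$ at every $v$.

\begin{lemma}\label{lemma: flat}
Let $f\in\mathcal F_Z$.
\begin{enumerate}
\item If $1\leq T'_v\leq T_v$ for all $v$, then $\Sob(f)\ll\Sob_{T'}(f)\ll\Sob_T(f)$.
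\item For any fixed $j$ we can write $f=\sum_DDf_D$, with $D$ running over the $T$-monomials of order $j$ and $\Sob_T(f_D)\ll\Sob_T(f)$.
\item If $D$ is a fixed differential operator and $b$ is $T$-bounded, then $\Sob_T(Df)$ and $\Sob_T(bf)$ are $\ll\Sob_T(f)$.
\item If $T_v=1$ and $b\in\SL_2(F_v)$, then $\Sob_T(bf)\ll\|b\|^{O(1)}\Sob_T(f)$.
\end{enumerate}
In the norm of $bf$, the number $Z$ is to be replaced by $O(\|b\|Z)$.
\end{lemma}

\begin{proof}
Only (3) needs an argument. Since $\operatorname{ad}(\mathfrak n_v)^3=0$, commuting an element of the Lie algebra past a $T$-monomial uses up at most two of its factors. This gives the bound for $Df$. For $bf$ we may work at one place, and by (1) and (4) we may assume that $T_v$ is large. Then $b=\bar\bn(s)b'$, where $s\ll1/T_v$ and $b'$ is bounded and normalizes $\mathfrak n_v$. We expand $\bar\bn(s)b'f$ in $s$ by Taylor's formula to order $j$. The main terms are covered by the bound for $Df$, and the remainder carries the factor $T_v^{-j}$.
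\end{proof}

\subsection{Representations of the affine group}\label{subsection: affine}

Let $R_S:=\SL_2(F_S)\ltimes\bu(F_S^2)$. Call a unitary representation of $R_S$ \emph{generic} if there is no $v\in S$ for which it has a nonzero vector fixed by $\bu(F_v^2)$. By Mackey's imprimitivity theorem \cite[Chapter 6]{Fol}, such a representation has the following model. There is a unitary representation $\tau$ of $F_S$ on a Hilbert space $\mathcal K$, and the vectors are functions $\Theta:\SL_2(F_S)\to\mathcal K$ with
\[ \Theta(\bn(s)m)=\tau(s)\Theta(m),\qquad\|\Theta\|^2=\int_{F_S^2}\|\Theta(m)\|^2\,d\eta, \]
where $\eta=(0,1)m$ is the bottom row of $m$. The group $\SL_2(F_S)$ acts by right translation, and $\bu(u)$ acts as multiplication by $\psi(\eta u)$. A bounded intertwining operator between generic representations comes from an operator of the same norm between the spaces $\mathcal K$ which intertwines the $\tau$'s. Smooth vectors are smooth functions, and by Sobolev's lemma
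\begin{equation}\label{eqn: Sobolev}
\|\Theta(1)\|\ll\sum_D\|D\Theta\|,
\end{equation}
with $D$ running over monomials of bounded degree in $\mathfrak{sl}_2(F_S)$.

By the spectral theorem we may write $\tau(s)=\psi(s\xi)$. For $T$ as above, with $T_v=1$ outside $S$, let $P_T$ be the spectral projection onto the set where $|\xi_v|\leq1/T_v$ for all $v$ with $T_v>1$. We put
\[ \cN_T(\Theta):=\|P_T\Theta(1)\|. \]
This quantity does not depend on the model, and it decreases as the $T_v$ increase.

We compare it with matrix coefficients. Let $t=(t_v)_{v\in S}$ have entries in $\{1,2,4,\dots\}$, and set
\[ \delta:=\diag(t,t^{-1}),\qquad\gamma_t:=\delta\bw. \]
For $r=(r_1,r_2)\in(F_S^\times)^2$ let
\[ m_1(r):=\ba(r_1)\,\bar\bn\Big({-\frac{r_2}{tr_1}}\Big),\qquad m_2(r):=\ba(r_2)\,\bar\bn\Big(\frac{r_1}{tr_2}\Big). \]
The bottom row of $m_2$ is $(r_1/t,r_2)$, and $m_2\gamma_t=\bn(t/r_1r_2)m_1$. Therefore
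\begin{equation}\label{eqn: matrix coefficient}
\langle\gamma_t\Theta_1,\Theta_2\rangle=\frac1{\N(t)}\int_{F_S^2}\Big\langle\tau\Big(\frac t{r_1r_2}\Big)\Theta_1(m_1(r)),\,\Theta_2(m_2(r))\Big\rangle\,dr.
\end{equation}

\begin{lemma}\label{lemma: projection to coefficient}
For a smooth vector $\Theta$,
\[ \cN_T(\Theta)^2\ll\N(T)^{-1+\eps}\sup\frac{\N(t)^2\,\big|\langle\gamma_t\,\bu(u)b_1D_1\Theta,\ \bu(u')b_2D_2\Theta\rangle\big|}{(1+\|u\|+\|u'\|)^B}. \]
The supremum is over $t$ with $t_v\leq T_v$, over $u,u'\in F_S^2$, over $t$-bounded $b_i\in\SL_2(F_S)$, and over monomials $D_i$ of degree $O_B(1)$ in $\mathfrak{sl}_2(F_S)$.
\end{lemma}

\begin{proof}
Let $S_1:=\{v:T_v>1\}$. Choose a smooth function $\chi$ on $F_{S_1}$, supported in $|s_v|\leq1$, whose Fourier transform is nonnegative and at least $1$ on $|\xi_v|\leq1$. Then
\[ \cN_T(\Theta)^2\leq\frac1{\N(T)}\int_{F_{S_1}}\chi(s/T)\langle\tau(s)\Theta(1),\Theta(1)\rangle\,ds. \]
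We split each variable smoothly into the range $|s_v|\leq2$ and dyadic ranges $|s_v|\asymp t_v\leq T_v$. This gives $O(\N(T)^\eps)$ pieces. At a place with a dyadic range we introduce a dummy variable $r_1$ and substitute $s_v=t_v/r_1r_2$. At the other places of $S$ we put $t_v=1$, fix $s_v$ (with $s_v=0$ outside $S_1$), and introduce two dummy variables. Each piece of the integral is then at most a constant times $\N(t)$ times the supremum of integrals
\[ \Big|\int\chi_1(r)\Big\langle\tau\Big(\frac t{r_1r_2}\Big)(\bn(s')\Theta)(1),\,\Theta(1)\Big\rangle\,dr\Big|. \]
Here $\chi_1$ lies in a bounded subset of $C_c^\infty((F_S^\times)^2)$, and $s'_v$ is $0$ at the dyadic places and $s_v-1/r_1r_2$ at the others.

Put $b_1(r):=m_1(r)^{-1}\bn(s')$ and $b_2(r):=m_2(r)^{-1}$. On the support of $\chi_1$ these matrices are $t$-bounded and have bounded derivatives. The integrand equals $I(r,r)$, where
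\[ I(r,r'):=\chi_1(r')\Big\langle\tau\Big(\frac t{r_1r_2}\Big)(b_1(r')\Theta)(m_1(r)),\,(b_2(r')\Theta)(m_2(r))\Big\rangle. \]
By Fourier inversion in $r'$ and repeated partial integration,
\[ I(r,r)=\iint(1+\|\beta\|^2)^{-B}\,(L_{r'}I)(r,r')\,\psi\big(\beta\cdot(r-r')\big)\,dr'\,d\beta \]
for a differential operator $L$ with constant coefficients. The lower right entry of $m_i(r)$ is $r_i$, so multiplication by $\psi(\pm\beta_ir_i)$ is the action of $\bu((0,\pm\beta_i)^{\mathsf T})$ on the $i$-th vector. We now integrate over $r$ first and apply \eqref{eqn: matrix coefficient}.
\end{proof}

For the converse, let $\ell_1,\ell_2$ run over the vectors in $F_S^\times$ with entries in $2^{\mathbb Z}$ such that $1/t_v\leq\ell_{1,v}/\ell_{2,v}\leq t_v$, and write
\[ \ell_v:=\max(\ell_{1,v},\ell_{2,v}),\qquad T_i:=\frac{t\ell_i}\ell,\qquad\Omega:=\prod_{v\in S}\Big(1+\frac{t_v|\xi_v|}{\ell_{1,v}\ell_{2,v}}\Big)^{-2}. \]
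Observe that $1\leq T_{i,v}\leq t_v$.

\begin{lemma}\label{lemma: coefficient to projection}
Let $\Theta_1,\Theta_2$ be smooth vectors, and let $\mathcal B$ be an operator of norm at most $1$ commuting with $R_S$. Then
\[ \langle\mathcal B\gamma_t\Theta_1,\Theta_2\rangle\ll\frac1{\N(t)}\sum_{\ell_1,\ell_2}\ \prod_{i=1}^2\ \N(\ell_i)\sup_{D,b}\big\|\Omega\,(Db\,\Theta_i)(\ba(\ell_i))\big\|, \]
where $b\in\SL_2(F_S)$ is $T_i$-bounded and $D$ is a monomial of bounded degree in $\mathfrak{sl}_2(F_S)$.
\end{lemma}

\begin{proof}
We start from \eqref{eqn: matrix coefficient}, with $\mathcal B$ acting on $\mathcal K$. Write $m_i=\ba(l_i)k_i$ with $l_i=r_i$. Where $k_1$ or $k_2$ is large we choose another representative with the same bottom row:
\begin{align*}
l_2&:=r_1/t,&k_2&:=\bn(1)\bw^{-1}\bn(tr_2/r_1)&&\text{at places with }|r_2|<|r_1|/t,\\
l_1&:=-r_2/t,&k_1&:=\bn(1)\bw^{-1}\bn(-tr_1/r_2)&&\text{at places with }|r_1|<|r_2|/t.
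\end{align*}
In all cases a direct calculation gives $\ba(l_2)k_2\gamma_t=\bn(t/l_1l_2)\ba(l_1)k_1$, so the integrand becomes
\[ \Big\langle\mathcal B\,\tau\Big(\frac t{l_1l_2}\Big)\Theta_1(\ba(l_1)k_1),\,\Theta_2(\ba(l_2)k_2)\Big\rangle. \]
At each place we have $|r_i|\leq|l_i|$ and $1/t\leq|l_1/l_2|\leq t$. The matrix $k_i$ is bounded, and its lower left entry is at most $|l_{3-i}/tl_i|$ in modulus.

Replacing $r$ by $cr$ multiplies the $l_i$ by $c$ and leaves the $k_i$ unchanged. We average this substitution smoothly over $c\in F_S^\times$ near $1$, and integrate by parts in $c^{-2}$ with the square of $1$ minus the Laplacian at each place. This produces a factor $\prod_v(1+t_v|\xi_v|/|l_1l_2|_v)^{-4}$, which we share between the two vectors. Finally we round $|l_{i,v}|$ down to a power of two $\ell_{i,v}$ and absorb $\ba(cl_i/\ell_i)k_i$ into $b$. The $r$ belonging to a given pair $\ell_1,\ell_2$ have measure $\ll\N(\ell_1)\N(\ell_2)$.
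\end{proof}

\section{Proof of Theorems \ref{thm: main} and \ref{thm: mean square}}\label{section: main proof}

Let $\cX:=\cX_2\times\cX_3$. A pair $g=(g_2,g_3)$ in $\SL_2(F_\infty)\times\SL_3(F_\infty)$ acts on $3\times2$ matrices by $Y\cdot g:=g_3^{-1}Yg_2$. The matrices of rank two at every place form a single orbit, which contains $Y_0:=\left(\begin{smallmatrix}1_2\\0\end{smallmatrix}\right)$. For $\nu\in F_\infty^\times$, the stabilizer of $\nu Y_0$ is the affine group, with $\SL_2$ embedded diagonally and $\bu(u)$ placed in the second factor. From now on $R_S$ acts on $\cX$ in this way.

Let $\mathcal L$ be one of the two lattices $\mathrm M_{3\times2}(\cO)$ and $\mathrm M_{3\times2}(\mathfrak d^{-1})$, where $\mathfrak d$ is the different, and let $\mathcal L'$ be the other. Unfolding orbit by orbit gives measures $\mu_Y$ on $\cX$ such that
\begin{equation}\label{eqn: unfolding}
\int_\cX\ \sum_{\substack{M\in\mathcal L\\\operatorname{rank}M=2}}\Phi(M\cdot g;g)\,dg=\int\mu_Y\big(\Phi(Y;\cdot)\big)\,dY
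\end{equation}
and
\begin{equation}\label{eqn: equivariance}
\mu_{Y\cdot g}(\Theta)=\mu_Y(g\Theta).
\end{equation}
Explicitly, $\mu_Y$ is the sum, over the $\Gamma_2\times\Gamma_3$-orbits of $M$, of the quotient measures on the images of $\{g:M\cdot g=Y\}$. By the convergence of the Siegel--Weil integral \cite{Weil}, the sum of a Schwartz function over $g_3^{-1}\mathcal L$ is integrable over $\cX_3$. So $\mu_Y$ has finite mass, which depends neither on $Y$ nor on $\Gamma_2$.

For any $S$ and $\nu$ we define
\[ \mu_{S,\nu}:=\int\mu_{\nu(Y_0,\,y)}\,e^{-\|y\|^2}dy,\qquad x:=\N(\nu)^6, \]
where $(Y_0,y)$ equals $Y_0$ at the places in $S$ and the variable matrix $y$ at the others. This measure is $R_S$-invariant. On each closed orbit above, the orbits of $\bu(F_\infty^2)$ are tori on which every $\bu(F_v^2)$ acts ergodically and on which $\phi$ has mean zero. Hence $f\otimes\phi$ is a smooth vector in the generic part of $L^2(\mu_{S,\nu})$.

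Our goal is the estimate
\begin{equation}\label{eqn: hypothesis}
\cN_T(f\otimes\phi)^2\ll(Z\,\N(T))^\eps\Big(\frac1{\N(T)}+x^{-\vartheta}\Big)\Sob_T(f)^2\,\Sob(\phi)^2
\end{equation}
for every $\vartheta<\frac13$. We call $\vartheta\in[0,\frac13)$ \emph{admissible} if \eqref{eqn: hypothesis} holds for both lattices and for all $S$, $\nu$, $T$, $Z$, $f\in\mathcal F_Z$ and $\phi$. The theorems need only the case where $S$ contains all places, but the other cases occur in the recursion.

\subsection{Auxiliary estimates}

The image of $\mu_Y$ in $\cX_2$ is invariant under $\SL_2(F_\infty)$. Together with \eqref{eqn: rapid decay} this gives
\begin{equation}\label{eqn: trivial}
\|f\otimes\phi\|_{L^2(\mu_{S,\nu})}\ll\|f\|_2\,\Sob(\phi).
\end{equation}
By \eqref{eqn: Sobolev}, it follows that $\vartheta=0$ is admissible, and that \eqref{eqn: hypothesis} is always true for $x\leq1$.

Until the end of \S\ref{subsection: recursion} we assume that $\vartheta$ is admissible. For $f_i\in\mathcal F_Z$ we write
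\[ \Theta_i:=f_i\otimes\phi_i\quad\text{and}\quad\Pi:=\Sob_t(f_1)\,\Sob_t(f_2)\,\Sob(\phi_1)\,\Sob(\phi_2). \]

\begin{lemma}\label{lemma: first bound}
For $\mathcal B$ as in Lemma \ref{lemma: coefficient to projection} we have, in $L^2(\mu_{S,\nu})$,
\[ \langle\mathcal B\gamma_t\Theta_1,\Theta_2\rangle\ll\frac{(Z\,\N(t))^\eps}{\N(t)}\Big(\frac1{\N(t)}+x^{-\vartheta}\Big)\Pi. \]
\end{lemma}

\begin{proof}
We apply Lemma \ref{lemma: coefficient to projection}. By Lemma \ref{lemma: flat}, $Db\,\Theta_i$ is a sum of $O(1)$ products $f\otimes\phi$ with $\Sob_{T_i}(f)\ll\Sob_t(f_i)$ and $\Sob(\phi)\ll\Sob(\phi_i)$.

By \eqref{eqn: equivariance}, translation by $\bz(\ell_i^{-1/3})$ is an isometry from $L^2(\mu_{S,\nu})$ onto $L^2(\mu_{S,\nu'})$, where $\nu'=\nu\ell_i^{1/3}$. It commutes with $\SL_2(F_S)$ and turns $\bu(u/\ell_i)$ into $\bu(u)$. So we obtain a model of the second space by sending $\Theta$ to $m\mapsto\N(\ell_i)\Theta(\ba(\ell_i)m)$. Its spectral variable is $\xi'=\xi/\ell_i^2$, and $\Omega\leq\prod_v(1+T_{i,v}|\xi_v'|)^{-2}$. Integration against $\chi_0(u)\bu(u)$ does not change the value of a vector at $m=1$. Consequently
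\[ \N(\ell_i)\big\|\Omega\,(f\otimes\phi)(\ba(\ell_i))\big\|\ll\sum_{T'}\prod_v\Big(\frac{T_v'}{T_{i,v}}\Big)^2\cN_{T'}(f\otimes\phi_{\ell_i}), \]
where the $T'_v$ run over the powers of two in $[1,T_{i,v}]$, and the right hand side is taken at the length $x\,\N(\ell_i)^2$.

We insert \eqref{eqn: hypothesis} and Lemma \ref{lemma: rescaling}. Since $\N(\ell)/\N(t)\leq\N(\ell_i)\leq\N(\ell)$, the last sum is
\[ \ll\frac{(Z\,\N(t))^\eps\,\N(\ell)^{-\eps}}{(1+\|\ell_i\|)^B}\Bigg(\frac{\N(\ell)^{\frac12}}{\N(t)^{\frac12}}+\frac{\N(\ell)^{\frac12-\vartheta}}{x^{\frac\vartheta2}}\Bigg)\Sob_t(f_i)\,\Sob(\phi_i). \]
Now multiply the bounds for $i=1,2$. Every $\ell$ comes from $O(\N(t)^\eps)$ pairs $\ell_1,\ell_2$, and the sum over $\ell$ converges.
\end{proof}

\subsection{Use of the Poisson summation formula}

In this subsection and the next we show that for $x\geq1$,
\begin{equation}\label{eqn: second bound}
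J:=\langle\gamma_t\Theta_1,\Theta_2\rangle\ll(Z\,\N(t))^\eps\Big(\frac1{\N(t)^2}+\frac{\N(t)}x+\frac{\N(t)^{2-6\vartheta}}{x^{1-\vartheta}}\Big)\Pi.
\end{equation}
By \eqref{eqn: trivial} we may assume that $\N(t)>Z^\eps$. In particular $S$ is not empty. We have $J=\mu_{S,\nu}(G\otimes\Psi)$ with
\[ G=G[f_1,f_2]:=\gamma_tf_1\cdot\overline{f_2},\qquad\Psi:=\delta\bw\phi_1\cdot\overline{\phi_2}. \]

For $y\in F_\infty^6$ put
\[ Y(y):=\nu\begin{pmatrix}y_1&y_2\\y_3/t^2&y_4\\y_5/t&y_6\end{pmatrix},\qquad Y'(y):=\frac1\nu\begin{pmatrix}-y_2&y_1\\-y_4&t^2y_3\\-y_6&ty_5\end{pmatrix}. \]
Let $\chi=\prod_v\chi_v$, where $\chi_v(y)=e^{-\|y\|^2}$ for $v\notin S$, while for $v\in S$ it is a bump function of integral $1$ supported close to $(1,0,0,1,0,0)$. On the support of $\chi$, let $k(y)\in\SL_3(F_S)$ be the matrix whose first two columns are those of $Y(y)/\nu$ and whose last column is a multiple of $(0,0,1)^{\mathsf T}$. The powers of $t$ are chosen so that both $k(y)$ and $\delta^{-1}k(y)\delta$ are bounded, together with their derivatives. Set
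\[ \Psi_y:=\chi(y)\,k(y)\Psi=\chi(y)\cdot\delta\big(\delta^{-1}k(y)\delta\big)\bw\phi_1\cdot\overline{k(y)\phi_2}. \]
By \eqref{eqn: equivariance} and \eqref{eqn: unfolding},
\[ J=\int\mu_{Y(y)}(G\otimes\Psi_y)\,dy=\frac{\N(t)^3}x\int_\cX G(g_2)\sum_{M\in\mathcal L}\Psi_y(g_3)\,dg, \]
where in the last sum $y$ is defined by $Y(y)=M\cdot g$. Matrices of lower rank do not meet the support of $\chi$.

The pairing $[Y,Y']:=\sum_i(Y_{i1}Y'_{i2}-Y_{i2}Y'_{i1})$ satisfies
\[ [g_3^{-1}Yg_2,\ g_3^{\mathsf T}Y'g_2]=[Y,Y']\quad\text{and}\quad[Y(y),Y'(y')]=y\cdot y'. \]
We apply Poisson summation in $M$ and then replace $g_3$ by $g_3^{-\mathsf T}$, which preserves $\Gamma_3$. Up to a constant factor, this gives
\begin{equation}\label{eqn: after Poisson}
J=\int_\cX G(g_2)\sum_{M\in\mathcal L'}\widehat\Psi_y(g_3^{-\mathsf T})\,dg,\qquad\text{where now }Y'(y)=M\cdot g,
\end{equation}
and $\widehat\Psi$ is the Fourier transform in $y$.

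Next we use the norms $\Sob_t(f_i)$ to suppress those $M$ for which
\[ \Delta:=y_2y_3-y_1y_4/t^2 \]
is small. For $E\in\mathfrak n_v$ let $E^\dagger:=\operatorname{Ad}(\gamma_t^{\pm1})E=-t_v^{-2}E^{\mathsf T}$. The product rule gives
\begin{align*}
G[f_1,Ef_2]&=E\,G[f_1,f_2]-G[E^\dagger f_1,f_2],\\
G[Ef_1,f_2]&=E^\dagger G[f_1,f_2]-G[f_1,E^\dagger f_2],
\end{align*}
and in each line the last term contains the factor $t_v^{-2}$. By Lemma \ref{lemma: flat} (2) and (3), $G$ is therefore a sum of $O(1)$ terms $D_1D_2^\dagger G[f_1',f_2']$. Here $D_1,D_2$ are $t$-monomials of order $B$, the dagger replaces every factor $E$ by $E^\dagger$, and $\Sob_t(f_i')\ll\Sob_t(f_i)$.

We integrate by parts over $\cX_2$. On the sum over $M$, the elements $E=ce_{12}$ and $E^\dagger$ act as the vector fields
\[ (\dot y_1,\dot y_3,\dot y_5)=-c\Big(y_2,\frac{y_4}{t^2},\frac{y_6}t\Big)\quad\text{and}\quad(\dot y_2,\dot y_4,\dot y_6)=c\Big(\frac{y_1}{t^2},y_3,\frac{y_5}t\Big), \]
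the remaining coordinates being fixed. Consider polynomials in $1/t_v$ and the real coordinates of $y$. Let $I$ be the ideal generated by $1/t_v$ and the coordinates of $y_{2,v}$, and let $I'$ be generated by $1/t_v$ and those of $y_{3,v}$. The first vector field has coefficients in $I$ and maps $I^iI'^j$ into $I^{i+1}I'^j$. The second has coefficients in $I'$ and maps $I^iI'^j$ into $I^iI'^{j+1}$. So the differential operator we end up applying to $\widehat\Psi_y$ has coefficients in $(II')^B$ at every $v\in S$. These coefficients are $\ll(1+\|y\|)^{O(B)}\prod_{v\in S}(|\Delta_v|+1/t_v)^B$.

Any derivative of $\widehat\Psi_y$, multiplied by any power of $1+\|y\|^2$, is the Fourier transform of an integrable combination of products $\delta\phi_1'\cdot\overline{\phi_2'}$ with $\Sob(\phi_i')\ll\Sob(\phi_i)$. We take this Fourier integral outside. After renaming the functions, it remains to bound
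\[ J':=\int_\cX G[f_1,f_2](g_2)\,\Psi'(g_3)\sum_{M\in\mathcal L'}\omega(y)\,dg,\qquad\Psi':=\delta^{-1}\phi_1\cdot\overline{\phi_2}, \]
where $\omega$ is a continuous function with
\begin{equation}\label{eqn: omega}
|\omega(y)|\leq(1+\|y\|)^{-B}\prod_{v\in S}\min\Big(1,|\Delta_v|+\frac1{t_v}\Big)^B.
\end{equation}

\subsection{Treatment of the dual sum}

As $x\geq1$, there is a unit of $\cO$ whose product with $\nu$ is $\gg1$ at all places. Hence the number of $M\in\mathcal L'$ with $\|y\|\leq K$ is
\[ \ll\big(K\,\N(t)\hgt(g_2)\hgt(g_3)\big)^{O(1)}\qquad(K\geq1), \]
with an exponent depending only on $F$. In view of \eqref{eqn: rapid decay}, this also justifies the interchanges made above. If $M$ has rank at most one, then $\Delta=0$. By \eqref{eqn: omega} and \eqref{eqn: rapid decay}, such $M$ contribute
\[ \ll\N(t)^{-B/2}(Z\,\N(t))^{O(1)}\,\Pi\ll\N(t)^{-2}\,\Pi, \]
because $\N(t)>Z^\eps$.

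By \eqref{eqn: unfolding} for the lattice $\mathcal L'$, the matrices of rank two contribute
\begin{equation}\label{eqn: rank two}
\frac{\N(t)^3}x\int\omega(y)\,\mu_{Y'(y)}(G\otimes\Psi')\,dy.
\end{equation}
We split this integral according to the dyadic size $K$ of $1+\|y\|$ and the set
\[ S':=\{v\in S:|\Delta_v|\geq1/t_v\}, \]
and we fix the components of $y$ at $S'$. With
\[ Q:=K\prod_{v\in S'}\max(1,|\Delta_v|^{-1})\prod_{v\in S\setminus S'}t_v, \]
the bound \eqref{eqn: omega} says that $\omega(y)\ll Q^{-B}$.

At the places in $S'$ we have $Y'(y)=\nu'k'\delta^{-1}Y_0$, where
\[ \nu':=\frac t\nu,\qquad k':=\begin{pmatrix}-y_2&y_1/t^2&0\\-y_4&y_3&0\\-y_6&y_5/t&-1/\Delta\end{pmatrix}\in\SL_3(F_{S'}). \]
Both $k'$ and $\delta k'\delta^{-1}$ have norm $\ll Q^{O(1)}$. By \eqref{eqn: equivariance} we may replace $Y'(y)$ by $\nu'Y_0$ at these places, provided that we replace $\Psi'$ by $\delta k'^{-1}\Psi'$ there. The function $G$ is not affected. Writing only the components at $S'$, the new integrand is
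\[ \gamma_t\big(f_1\otimes\bw^{-1}k'^{-1}\overline{\phi_2}\big)\cdot\overline{\big(f_2\otimes\delta k'^{-1}\delta^{-1}\overline{\phi_1}\big)}. \]
The components of $\gamma_t$ and $\delta^{-1}$ at $S\setminus S'$ are absorbed into $f_1$ and $\phi_1$. If $t'$ is the restriction of $t$ to $S'$, the integrand thus has the form $\gamma_{t'}\Theta_1'\cdot\overline{\Theta_2'}$. By Lemma \ref{lemma: flat}, the corresponding product of norms is $\ll Q^{O(1)}\Pi$, with $Z$ replaced by $O(Z\,\N(t))$.

At the places outside $S'$ we put $\nu'_v:=Kt_v^2/\nu_v$, so that $Y'(y)/\nu'$ is bounded there. Integrating $\omega(y)\mu_{Y'}$ over these components of $y$ gives an $R_{S'}$-invariant complex measure which is dominated by $Q^{O(1)-B}\mu_{S',\nu'}$. Its density is an invariant function, so it is a multiple of an operator $\mathcal B$ as in Lemma \ref{lemma: first bound}. We apply that lemma with $S'$, $t'$ and $\nu'$, noting that
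\[ \N(\nu')^6\geq\N(t)^6/x\quad\text{and}\quad\N(t')\geq\N(t)/Q^2. \]
The exponents $O(1)$ depend only on $F$ and the degrees of the norms in Lemma \ref{lemma: first bound}. So we may choose $B$ large enough to make the remaining integral and the sum over $K$ converge. We conclude that \eqref{eqn: rank two} is
\[ \ll(Z\,\N(t))^\eps\,\frac{\N(t)^2}x\Big(\frac1{\N(t)}+\frac{x^\vartheta}{\N(t)^{6\vartheta}}\Big)\Pi. \]
This proves \eqref{eqn: second bound}.

\subsection{The recursion}\label{subsection: recursion}

Let $x\geq1$. We insert \eqref{eqn: second bound} into Lemma \ref{lemma: projection to coefficient}. By Lemma \ref{lemma: flat}, the vectors occurring there are sums of $O(1)$ products with
\[ \Pi\ll(1+\|u\|+\|u'\|)^{O(1)}\,\Sob_T(f)^2\,\Sob(\phi)^2, \]
where the exponent does not depend on the number $B$ in that lemma. It follows that
\[ \cN_T(f\otimes\phi)^2\ll\frac{(Z\,\N(T))^\eps}{\N(T)}\Big(1+\frac{\N(T)^3}x+\frac{\N(T)^{4-6\vartheta}}{x^{1-\vartheta}}\Big)\Sob_T(f)^2\,\Sob(\phi)^2. \]
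Put
\[ \vartheta':=\frac{1-\vartheta}{4-6\vartheta},\qquad\text{so that}\quad0<\frac13-\vartheta'=\frac{1/3-\vartheta}{4-6\vartheta}\leq\frac12\Big(\frac13-\vartheta\Big). \]
If $\N(T)\leq x^{\vartheta'}$, the bracket above is at most $3$. Otherwise we first decrease the $T_v$ until $\N(T)=x^{\vartheta'}$, which can only increase $\cN_T$ and decrease $\Sob_T$. So $\vartheta'$ is admissible. Starting from $\vartheta=0$, we obtain the admissible values $\frac14,\frac3{10},\frac7{22},\dots$, which tend to $\frac13$. Hence \eqref{eqn: hypothesis} holds for every $\vartheta<\frac13$.

\subsection{The shifted convolution sums}\label{subsection: sums}

We now let $S$ contain all archimedean places, and take $\mathcal L=\mathrm M_{3\times2}(\cO)$ and $\nu=X^{1/6}$, so that $x=\N(X)$. Let $q$ be the index of $\Gamma_2$, and let $V$ be the covolume of the lattice $\Lambda:=\{s\in\mathfrak q:\bn(s)\in\Gamma_2\}$.

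The contribution of $M=Y_0$ to $\mu_{\nu Y_0}$ is a multiple $\asymp1/q$ of a fixed Haar measure on the closed orbit $R_S\,\bz(\nu)$. For $m\in\SL_2(F_\infty)$ and $s\in F_\infty/\Lambda$ put
\[ (\mathcal I\Theta)(m)(s):=\int_{(F_\infty/\mathfrak q)^2}\Theta\big(\bu(u)\bn(s)\ba(\nu^3)m\,\bz(\nu)\big)\psi(-u_2)\,du, \]
with probability measures on all tori. This map intertwines $L^2(\mu_{\nu Y_0})$ with the model in which $\mathcal K=L^2(F_\infty/\Lambda)$ and $\tau(s)$ is translation by $s/X$. The bottom row of $\ba(\nu^3)m$ is $\nu^3\eta$, and this change of variables has Jacobian $x$. Bessel's inequality in $u$, followed by unfolding, therefore gives $\|\mathcal I\|^2\ll q/(xV)$. Hence
\begin{equation}\label{eqn: lower bound}
\sum_{|h_v|\leq H_v}|c(h)|^2\ll\frac q{xV}\,\cN_T(f\otimes\phi)^2,\qquad T_v:=\max\Big(1,\frac{X_v}{H_v}\Big),
\end{equation}
where $c(h)$ is the coefficient of $\psi(hs)$ in $\mathcal I(f\otimes\phi)(1)(s)$.

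It remains to choose $\phi$ and $f$. Let $\alpha(n)$ stand for $d(n)$ or $a(n)$. By a partition of unity and Fourier inversion we may assume that $w(y_1,y_2)=w_1(y_1)w_2(y_2)$, where the $w_i$ have small supports. This is permitted because the norms below are bounded by finitely many derivatives of the $w_i$.

By newform theory \cite{JPSS, Mat}, the finite part of $\pi$ contains a vector whose Whittaker function at $\diag(n,1,1)$, $n\in F^\times$, is $\lambda(n)/\N(n)$ for $n\in\cO$ and $0$ otherwise. We complete it by an archimedean vector whose Whittaker function does not vanish at $\diag(-y,1,1)$ for $y$ in the support of $w_1$. Convolution along $\bn(F_\infty)$ with a suitable Schwartz function changes these values to $\N(y)w_1(y)$, and the other values on this line to $0$. Let $\phi$ be the restriction of the resulting cusp form to $\SL_3(F_\infty)$, and choose $\mathfrak q$ so that the finite part is fixed by the principal congruence subgroup of level $\mathfrak q$. As $\ba(\nu^3)\bz(\nu)=\nu^2\diag(1/X,1,1)$, the Fourier expansion gives, up to a constant of modulus one,
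\begin{equation}\label{eqn: expansion of phi}
\int\phi\big(\bu(u)\bn(s)\ba(\nu^3)\bz(\nu)\big)\psi(-u_2)\,du=\frac1x\sum_n\lambda(n)\,w_1\Big(\frac nX\Big)\psi(-ns).
\end{equation}

We carry out the same construction with $\sigma$, or with the Eisenstein series whose $L$-function is $\zeta_F(s)^2$. This gives a function $f_0$, invariant under a congruence subgroup $\Gamma_2$, such that
\begin{equation}\label{eqn: expansion of f}
f_0\big(\bn(s)\ba(\nu^3)\big)=\frac1{x^{1/2}}\sum_m\alpha(m)\,w_2\Big(\frac mX\Big)\psi(ms),
\end{equation}
again up to a constant of modulus one. There is no constant term, because the Fourier transform of the convolution kernel is supported in $F_\infty^\times$. For the same reason we have $f_0=\mathcal D^jf_j$ for every $j$, where $\mathcal D$ is the product of the Laplacians of the $\mathfrak n_v$ and $f_j$ is a function of the same kind as $f_0$.

The points $\bn(s)\ba(\nu^3)$ have height $\ll x$. Let $Z$ be a large multiple of $x$, and let $\chi_Z\in\mathcal F_Z$ be $\SL_2(\cO)$-invariant with bounded derivatives and equal to $1$ near these points. We put $f:=\mathcal D^j(\chi_Zf_j)$ with $j$ large. Then \eqref{eqn: expansion of f} holds for $f$ as well, and
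\[ \Sob_T(f)\ll\Sob(\chi_Zf_j)\ll x^\eps. \]
The last bound is clear for cusp forms. The Eisenstein series and its derivatives are $O(y^{1/2}\log y)$ in a cusp with measure $dy/y^2$, so in that case only a power of $\log Z$ is lost.

By \eqref{eqn: expansion of phi} and \eqref{eqn: expansion of f}, $x^{3/2}|c(h)|$ equals $|D_w(X;h)|$ or $|A_w(X;h)|$. Enlarging $H$ if necessary, we may assume that $\N(T)\leq x$. Since $1/\N(T)\leq\N(H)/x$, Theorem \ref{thm: mean square} follows from \eqref{eqn: lower bound} and \eqref{eqn: hypothesis}. Theorem \ref{thm: main} is the case $H_v=|h_v|$, or $H_v=1$ if $h=0$.

\section{Proof of Theorem \ref{thm: subgroups}}

The estimates \eqref{eqn: hypothesis} and \eqref{eqn: lower bound} are uniform in $\Gamma_2$, so we may take $\Gamma_2=\Gamma$. Then $V\geq r$. We keep the function $\phi$ from \S\ref{subsection: sums}.

Lift $r^{-\kappa/2}\varphi$ to a function on $\Gamma\backslash\SL_2(\mathbb R)$ in the usual way. Its Sobolev norms are $\ll_\kappa\|\varphi\|$, and its value at $\bn(s)\ba(x^{1/2})$ is
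\[ \sum_{m\geq1}\frac{a(m)}{m^{1/2}}\,W\Big(\frac m{rx}\Big)e\Big(\frac{ms}r\Big),\qquad W(y):=y^{\kappa/2}e^{-2\pi y}. \]
Only positive $m$ occur, so we may assume that $w_2$ is supported in $(0,\infty)$. We convolve with the Schwartz function whose Fourier transform is $y^{1/2}w_2(y)/W(y)$, and truncate as before. This gives $f\in\mathcal F_Z$ with $Z\ll x$ and $\Sob_T(f)\ll\|\varphi\|$, such that
\[ f\big(\bn(s)\ba(x^{1/2})\big)=\frac1{(rx)^{1/2}}\sum_ma(m)\,w_2\Big(\frac m{rx}\Big)e\Big(\frac{ms}r\Big). \]
By \eqref{eqn: expansion of phi}, the sum in Theorem \ref{thm: subgroups} has modulus $r^{1/2}x^{3/2}|c(h/r)|$. We apply \eqref{eqn: lower bound} and \eqref{eqn: hypothesis} with $H=x^{2/3}$ and $T=x^{1/3}$, and find that its square is
\[ \ll rx^3\cdot\frac q{xr}\cdot x^{-\frac13+\eps}\|\varphi\|^2=q\,x^{\frac53+\eps}\|\varphi\|^2. \]
This proves Theorem \ref{thm: subgroups}.

\end{document}
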